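# The merge tree of the metric graph GFF: crossing probabilities at all heights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the metric graph Gaussian free field (GFF) in a lattice polygon whose boundary values are alternately high and low, and otherwise arbitrary. As the level decreases, the level-set clusters attached to the high arcs merge. We prove that this whole process has a conformally invariant scaling limit, and we compute its law. The merges are encoded by a quadrangulation of the polygon with a real height on each face. The joint law of the quadrangulation and the heights is given by contour integrals of explicit Fredholm determinants.

## 1 Introduction

This paper studies level-set percolation of the metric graph GFF in a polygon, at all levels simultaneously. Let $2\lambda$ be the height gap of Schramm and Sheffield [SS]; for unit conductances, $\lambda=\sqrt{\pi/8}$. Take a rectangle with boundary value $\mu$ on two opposite sides and $-\mu$ on the other two. Ding, Wirth and Wu [DWW] showed that the probability of a positive crossing has different limits for the discrete and the metric graph GFF. Liu and Wu [LW] proved that for $\mu=2\lambda$ the second limit is $q^4$, where $q$ is the cross-ratio, and they treated all polygons with data $\pm2\lambda$. Their proof builds on [PW] and [ALS]. Karrila, Peltola and Schoug [KPS] extended these formulas to boundary values in $2\lambda\mathbb Z$.

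In these formulas, all boundary values and all levels differ by multiples of $2\lambda$. Percolation, however, is a process in a real level. For real levels, Lupu and Werner [LuW] found exact laws that involve two sets of boundary points. They also observed that joint laws for three points are not determined by effective conductances. Our goal is the joint law of all connections between boundary arcs, at all real levels, for arbitrary real boundary values.

**Setup.** Let $(\Omega;y_1,\dots,y_{2N})$, $N\ge2$, be a Jordan domain with marked boundary points in counterclockwise order. Let $\Omega^\delta$ be bounded by a simple loop of $\delta\mathbb Z^2$, and assume that these loops converge uniformly to $\partial\Omega$ as parametrized curves. Boundary data are transported by the parametrizations. Let $\phi$ be the metric graph GFF on $\tilde\Omega^\delta$, **measured in units of $2\lambda$**. Fix a conformal map from $\Omega$ onto $\mathbb H$ that sends the marked points to $x_1<\dots<x_{2N}$. We use it to identify boundary arcs with intervals.

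The boundary value on $I_j=(y_jy_{j+1})$ is $h_j\in\mathbb R$. We call $I_j$ a *peak* for even $j$ and a *valley* for odd $j$, and we assume that each peak is higher than its two neighbours. For peaks $I_i\ne I_j$, set
$$H^\delta_{ij}=\sup\{t:\ \text{a path in }\{\phi>t\}\text{ joins }I_i\text{ to }I_j\}.$$
Paths may run along the boundary. This matrix records the crossing events at every level.

Let $Q$ be a dissection of the $2N$-gon into $N-1$ quadrilaterals, which we call faces. Each side of a face $f$ cuts off a boundary interval. The side is a *peak side* if this interval begins and ends with peaks, and a *valley side* otherwise. The two types alternate around $f$. Write $f\prec g$ if $g$ is adjacent to $f$ across a peak side of $f$. We say that *the merge tree is $(Q,(H_f))$* if $H_f<H_g$ whenever $f\prec g$, and
$$H^\delta_{ij}=\min\{H_f:\ f\text{ lies on the path from }I_i\text{ to }I_j\text{ in the dual tree of }Q\}\quad\text{for all }i,j.\tag{1.1}$$
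Thus $H_f$ is the level at which the two peak sides of $f$ become connected.

A box $\prod_f(a_f,b_f]$ is *admissible* if $b_f\le a_g$ whenever $f\prec g$, and $b_f<h_j$ whenever the peak $I_j$ is a side of $f$. For a function $\Phi$ of $\mathbf t=(t_f)$, put
$$\Delta\Phi=\sum_{\mathbf t\in\prod_f\{a_f,b_f\}}(-1)^{\#\{f:\,t_f=a_f\}}\Phi(\mathbf t).$$

**Theorem 1.1.** *For every quadrangulation $Q$ and every admissible box,*
$$\lim_{\delta\to0}\mathbb P\big[\text{the merge tree is }(Q,(H_f))\text{ with }H_f\in(a_f,b_f]\text{ for all }f\big]=\Delta\Phi_Q.\tag{1.2}$$
*Here $\Phi_Q(\mathbf t)=0$ if $t_f<h_j$ for some valley $I_j$ that is a side of a face $f$. Otherwise*
$$\Phi_Q(\mathbf t)=\oint\det(1+\mathcal K_{Q,\mathbf t})\prod_f\frac{d\eta_f}{2\pi i\,\eta_f}\,\frac{d\xi_f}{2\pi i\,\xi_f(1-\xi_f)},\qquad|\eta_f|=1,\ |\xi_f|=\tfrac12,\tag{1.3}$$
*where $\mathcal K_{Q,\mathbf t}$ is the bounded kernel (4.3), built from elementary functions.*

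The second theorem shows that (1.2) accounts for all of the mass.

**Theorem 1.2.** *The matrix $(H^\delta_{ij})$ converges in law, and its limit is conformally invariant.*

*If the valley values are distinct, the limit is the matrix (1.1) of a random pair $(Q,(H_f))$, whose law is determined by (1.2). Where each $H_f$ exceeds the values of the valleys that are sides of $f$, this law has the real-analytic density $\big(\prod_f\partial_{t_f}\big)\Phi_Q$.*

*In general the limit law is $1$-Lipschitz in $(h_j)$ for the $L^\infty$ transport distance. The case of equal valley values is therefore obtained by perturbation.*

For $N=2$, the probability of crossing the rectangle at level $t$ tends to $1-\Phi_Q(t)$, for every $\mu>0$ and $-\mu\le t<\mu$. For $N\ge3$, the theorems give joint laws at levels whose differences are arbitrary.

Here is a case in which the answer is elementary. Let $N=3$, $h_1=h_5=s<t=h_3$ and $h_2=h_4=t+1$. Write $x_{ij}=x_i-x_j$ and $D=t+1-s$. Then
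$$\lim_{\delta\to0}\mathbb P[H^\delta_{24}>t,\ H^\delta_{26}\le s]=\Big(\frac{x_{32}x_{54}}{x_{42}x_{53}}\Big)^{D}\Big(\frac{x_{21}x_{65}}{x_{51}x_{62}}\Big)^{D(h_6-s)}.\tag{1.4}$$

The proof is a planar reflection principle. It uses neither SLE nor the continuum GFF. Near one face we approximate the boundary data by rapidly oscillating data that are integers relative to the level of that face. The event attached to the face can then be exchanged for a signed combination of other boundary data, all lying on one side of that level. Because of this one-sidedness, the exchange does not disturb the events at the other levels, so it can be iterated. We do not treat the discrete GFF, nor the joint law with the sublevel clusters.

Several ingredients have precedents. The link pattern expansion in Lemma 3.1 appears in [KW, PW]. Weights in $SL_2$ were used for loop ensembles by Kenyon [Ke] and Dubédat [Du]. The kernel is integrable in the sense of [IIKS], and our contour network is similar in spirit to the construction of $c=1$ blocks by Hao and Neitzke [HN].

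**Outline.** Section 2 collects facts on merge trees and estimates for the metric graph GFF. Section 3 proves the linear relations behind the reflection principle. Section 4 defines the determinants and shows how they change when a face is removed. Section 5 proves both theorems.

## 2 Preliminaries

### 2.1 Merge trees

Write $S\leftrightarrow_sS'$ if a path in $\{\phi>s\}$ joins $S$ to $S'$. We place the jumps of the boundary data at midpoints of edges, and use the lower of the two values at a jump.

A face $f$ with corners $i<j<k<l$ defines the intervals
$$L_f=(x_i,x_j),\quad M_f=(x_j,x_k),\quad R_f=(x_k,x_l),\quad V_f=(x_i,x_l),$$
and the complement $P_f$ of $V_f$. We call $f$ *low* if $i$ is odd, so that $M_f$ and $P_f$ are its peak sides. Otherwise $f$ is *high*. It is *innermost* if $L_f,M_f,R_f$ are single arcs. The *root face* is the one with $P_f=I_{2N}$, and it is low.

The faces containing a given vertex form a $\prec$-chain. The first face in the chain has the adjacent valley as a side, and the last has the adjacent peak as a side.

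For an edge $e$ of $Q$, let $\mathrm{Conn}(e,s)$ be the event that the two peaks adjacent to the endpoints of $e$ are joined at level $s$. Let $\mathrm{Iso}(e,s)$ be the event that the two boundary intervals determined by $e$ are not joined at level $s$. Put
$$E=\bigcap_f\Big(\bigcap_{e\text{ valley side of }f}\mathrm{Conn}(e,a_f)\ \cap\bigcap_{e\text{ peak side of }f}\mathrm{Iso}(e,b_f)\Big).\tag{2.1}$$

**Lemma 2.1.** *For an admissible box, $E$ is the event in (1.2).*

*Proof.* A valley above level $s$ is joined at that level to both adjacent peaks. With this remark, (1.1) implies every event in (2.1).

Conversely, assume $E$. Let $H_f$ be the supremum of the levels at which the peak sides of $f$ are joined. Then $H_f\in(a_f,b_f]$. The two end peaks of a peak side of $f$ are joined at level $b_f$: either they coincide, or this side is a valley side of a face $g\succ f$. By planarity, all peaks adjacent to corners of $f$ are therefore joined at every level below $H_f$. This gives "$\ge$" in (1.1). The minimum in (1.1) is attained at a face that the dual path crosses through its two peak sides, which gives "$\le$". ∎

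If the merges occur one at a time, the merge tree exists. Indeed, the partition of the peaks at level $t$ is non-crossing. Encode it by matching the right end of each peak with the left end of the next peak in its block. A merge replaces two pairs of the matching by the other two sides of a quadrilateral, and these quadrilaterals tile the polygon.

### 2.2 Metric graph GFF and first passage sets

We refer to [Lu, LuW] for the facts in this subsection. Let $G$ be $\tilde\Omega^\delta$, or the graph left after removing an optional set, whose boundary is then added to $\partial G$. For boundary data $h$, let $\mathcal E(h)$ be the Dirichlet energy of its harmonic extension, with boundary edges not counted. In our units the partition function is $Z(h)=\exp(-\frac\pi4\mathcal E(h))$.

The first passage set $K_t(S)$ is the closure of the set of points joined to $S\subset\partial G$ at level $t$. It is optional. Almost surely it contains no boundary vertex at which $h\le t$.

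Let $K$ be optional, and let $Z_K(h)$ be the partition function of $G\setminus K$ with boundary values $\phi$ on $K$. If $h$ and $h'$ agree outside $W\subset\partial G$, then on $\{K\cap W=\emptyset\}$ the laws of $(K,\phi|_K)$ satisfy
$$\frac{d\mathbb P_{h'}}{d\mathbb P_h}=\frac{Z_K(h')/Z(h')}{Z_K(h)/Z(h)}.\tag{2.2}$$
This is the strong Markov property combined with the form of the Gaussian density.

Let $\nu(x,y)$ be the mass of Brownian excursions in $G$ between $x,y\in\partial G$. Let $\nu_K(x,y)$ be the mass of those that hit $K$, and put
$$D_K(g)=\sum_{x,y}\nu_K(x,y)g(x)g(y).$$
If $g$ vanishes on $K$, then $D_K(g)$ is the least energy of a function that is zero on $\partial G$ and equals the harmonic extension of $g$ on $K$. For $K=K_t(S)$, (2.2) becomes
$$\frac{d\mathbb P_{h'}}{d\mathbb P_h}=\exp\Big(-\frac\pi4\big[D_K(h'-t)-D_K(h-t)\big]\Big),\tag{2.3}$$
where the terms with $x,y\notin W$ cancel.

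Suppose that $h-t=g_1+g_2$, where $g_1,g_2\ge0$ have separated supports. Comparing with $g_1-g_2$ gives
$$\mathbb P_h[\operatorname{supp}g_1\not\leftrightarrow_t\operatorname{supp}g_2]=\exp\big(-\pi\nu(g_1,g_2)\big).\tag{2.4}$$

We also use two consequences of Dirichlet's principle. First, $\nu(A,B)$ is at most the energy of any function equal to $0$ on $A$ and to $1$ on $B$. Second, $\sum\nu(x,y)(\theta(x)-\theta(y))^2$ is bounded uniformly in $\delta$ for a Lipschitz function $\theta$ on the plane.

### 2.3 Estimates

For $W\subset\partial G$, let $W_\rho$ be the set of points of $\partial G$ within distance $\rho$ of $W$. Given $r>0$, fix a $(2/r)$-Lipschitz function $\theta$ with values in $[0,\pi/2]$, equal to $\pi/2$ within distance $2r$ of $W$ and to $0$ beyond distance $3r$.

**Lemma 2.2.** *Let $|h-t|\le m$ and $S\subset\partial G\setminus W_{3r}$. Put $K=K_t(S)$ and $\mathcal A=\{K\cap W_{3r}=\emptyset\}$. The following hold, with $C$ depending only on $m$, $r$ and $\Omega$.*

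1. $\mathbb E\big[1_{\mathcal A}\exp\big(\frac\pi4D_K((h-t)\sin\theta)\big)\big]\le C$.
2. *For $W'\subset W_r$ and $\kappa>0$,*
$$\mathbb E\big[1_{\mathcal A}\big(1-e^{-\kappa^2D_K(1_{W'})}\big)\big]\le C\kappa\,\nu(W',\partial G\setminus W_{2r}).$$
*In particular $\mathbb P[\mathcal A,\ D_K(1_{W_r})>x]\le Cx^{-1/2}$.*
3. *If $W$ is an arc of $\partial\Omega^\delta$ and $G$ coincides with $\tilde\Omega^\delta$ within distance $3r$ of $W$, then*
$$\lim_{\epsilon\to0}\limsup_{\delta\to0}\mathbb P[\mathcal A,\ \operatorname{dist}(K,W)<\epsilon]=0,$$
*uniformly in $G$, $h$ and $S$.*

*Proof.* Put $g=h-t$ and $h'=t+g\cos\theta$. We localize as in the IMS formula for Schrödinger operators:
$$D_K(g)-D_K(g\cos\theta)=D_K(g\sin\theta)+\sum\nu_K(x,y)g(x)g(y)\big(1-\cos(\theta(x)-\theta(y))\big).$$
The last sum is bounded. By (2.3), on $\mathcal A$ we have
$$\frac{d\mathbb P_h}{d\mathbb P_{h'}}\le C\exp\big(-\tfrac\pi4D_K(g\sin\theta)\big)\le C.$$
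This proves (1).

Let $h''$ equal $t$ on $W_{2r}$ and $t+m$ elsewhere. Since $h'\le h''$, the set $K$ under $h'$ is dominated by $K''=K_t(\partial G\setminus W_{2r})$ under $h''$. The set $K''$ avoids $W'$ under both $h''$ and $h''-\kappa1_{W'}$. Hence the density (2.3) has mean one, which reads
$$\mathbb E_{h''}\exp\big(-\tfrac\pi4\kappa^2D_{K''}(1_{W'})\big)=\exp\big(-\tfrac\pi2\kappa m\,\nu(W',\partial G\setminus W_{2r})\big).$$
This proves (2).

For (3), the Beurling estimate shows that the harmonic extension of $1_{W_r}$ is at least $1/2$ within distance $cr$ of $W$. Suppose that $K$ comes within $\epsilon$ of $W$, and consider the lattice squares of radius $k\delta\in[2\epsilon,cr/4]$ around the place of approach. Each contains a path of at most $8k$ edges from $K$ to $\partial G$, and these paths are disjoint. So $D_K(1_{W_r})\ge c'\log(r/\epsilon)-C$, and (2) applies. ∎

The same statements hold for clusters of $\{\phi<t\}$.

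Let $V$ be an open boundary arc. Partition $\partial\Omega$ into finitely many arcs, one of which is $V$. Let $\pi_s$ be the partition of this set of arcs generated by $\leftrightarrow_s$; in particular, $V$ is treated as wired. A *$V$-event* is an event determined by finitely many $\pi_s$.

By Möbius inversion, the indicator of a $V$-event is a linear combination of indicators of *basic events* $\{\pi_s\text{ refines }\rho_s\text{ for each }s\}$. Let $S_s$ be the union of the arcs outside the $\rho_s$-block of $V$. A basic event is determined by the field on $K=\bigcup_sK_s(S_s)$, and it implies $K\cap V=\emptyset$.

**Lemma 2.3.** *Let $V_0\subset V$ be a compact arc. Let $h_n,h_n'$ be uniformly bounded piecewise constant data that agree outside $V_0$. Suppose that the harmonic extension of $h_n-h'_n$ tends to $0$ locally uniformly in $\Omega$. Then for every $V$-event $A$,*
$$\lim_n\limsup_{\delta\to0}\big|\mathbb P_{h_n}[A]-\mathbb P_{h_n'}[A]\big|=0.$$

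*Proof.* We may assume that $A$ is basic. By Lemma 2.2(3), we may intersect it with $\{\operatorname{dist}(K,V_0)\ge\epsilon\}$. The resulting event depends only on the field outside the $\epsilon/2$-neighbourhood of $V_0$.

For large $n$ and small $\delta$, the discrete harmonic extension of $h_n-h_n'$ is uniformly small outside the $\epsilon/4$-neighbourhood. Multiplied by a cutoff, it has zero boundary values and, by Caccioppoli's inequality, small energy. By the Cameron–Martin formula, the two restricted fields are close in total variation. ∎

For piecewise constant $h$ with jumps $J_a$ at real points $z_a$, define
$$U(h)=\prod_{a<b}|z_a-z_b|^{J_aJ_b/2}.$$

**Lemma 2.4.** *Let $h,h'$ have jumps at the same points, with $J'_a=\pm J_a$.*

1. *$Z(h')/Z(h)\to U(h')/U(h)$ as $\delta\to0$.*
2. *Suppose that $h$ and $h'$ vanish outside a compact arc $V_0$. Remove from $\Omega^\delta$ any union of lattice-connected sets attached to the boundary, at distance at least $\epsilon$ from $V_0$. Let $O^\delta$ be the component bordering $V_0$, with zero data on its new boundary. Then every sequence $\delta\to0$ has a subsequence along which (1) holds in $O^\delta$, for some distinct points $z_a$ in the same order that depend only on the subsequence.*

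*Proof.* In (2), pass to a Carathéodory limit of the simply connected domains $O^\delta$. In both cases write $\mathcal E(h')-\mathcal E(h)=\mathcal E(h'-h,h'+h)$. The functions $h'\pm h$ have no common jump.

Their discrete harmonic extensions converge on compact sets, together with their gradients [CS]. A thin boundary layer contributes uniformly little. Indeed, the Beurling estimate and Caccioppoli's inequality give three bounds for each extension:

- its energy is $O(1)$ in every dyadic annulus around one of its jumps;
- its energy is $O(\rho^\gamma)$, for some $\gamma>0$, in the $\rho$-ball around a jump of the other function;
- its energy in a boundary layer away from the jumps tends to $0$ with the width.

Now apply the Cauchy–Schwarz inequality. Finally, in $\mathbb H$ one has $\mathcal E(g,g')=-\frac1\pi\sum J_a(g)J_b(g')\log|z_a-z_b|$. ∎

## 3 Linear relations between conformal block functions

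A *profile* is a sequence $\sigma$ of steps $\pm1$, viewed also as a walk started from $0$. It is *balanced* if it ends at $0$. For $z_1<z_2<\cdots$, set $U_\sigma=\prod_{a<b}(z_b-z_a)^{\sigma_a\sigma_b/2}$. For a non-crossing pairing $\beta$, let $\langle\beta,\sigma\rangle=1$ if every link of $\beta$ joins opposite steps, and $0$ otherwise. Extend this linearly in $\sigma$.

Identify a profile with a vector in a tensor power of $\mathbb C^2$: an up-step at position $a$ is $e_1$, and a down-step is $(-1)^ae_2$. Then $\langle\beta,\cdot\rangle$ is the $SL_2$-invariant form $\prod_{\text{links}}u_{\rm odd}\wedge u_{\rm even}$, where $\wedge$ is the determinant. The lowering and raising operators act by
$$\mathsf F\sigma=\sum_{a\text{ up}}(-1)^a\sigma^a,\qquad\mathsf E\sigma=\sum_{a\text{ down}}(-1)^a\sigma^a,\tag{3.1}$$
where $\sigma^a$ is $\sigma$ with step $a$ reversed.

**Lemma 3.1.** *If a combination $\sum c_\sigma\sigma$ of balanced profiles pairs to zero with every $\beta$, then $\sum c_\sigma U_\sigma\equiv0$.*

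*Proof.* Let $\sigma$ end at height $2$. The function $\prod_a(z-z_a)^{-\sigma_a}$ is $O(z^{-2})$ at infinity, and its residue at an up-step $a$ is $(-1)^aU_{\sigma^a}/U_\sigma$. These residues sum to zero. So the functional $\sigma\mapsto U_\sigma$ on balanced profiles has weight zero and annihilates the image of $\mathsf F$. It is therefore $SL_2$-invariant. By Rumer's theorem [KR], invariant multilinear forms are spanned by the $\langle\beta,\cdot\rangle$. ∎

This is the only place where the value of the height gap matters: in our units it produces the exponent $1/2$ in $U_\sigma$.

For $\alpha,\alpha'\in\mathbb C$ with $\zeta=1-\alpha\alpha'\ne0$, put
$$g_L=\begin{pmatrix}1&0\\\alpha&1\end{pmatrix},\qquad g_M=g_L\begin{pmatrix}1&\alpha'/\zeta\\0&1\end{pmatrix},\qquad g_R=\begin{pmatrix}1&\alpha'\\0&1\end{pmatrix}.\tag{3.2}$$
Let $\sigma_0=(\sigma_L,\sigma_M,\sigma_R)$ be a concatenation of three balanced, possibly empty, profiles with $\sigma_L,\sigma_R\le0\le\sigma_M$. Apply $g_L,g_M,g_R$ to the steps of the respective parts. The balanced terms of the result contain equal powers of $\alpha$ and $\alpha'$, so they form a Laurent polynomial $\sum_k\zeta^k\sigma_0^{[k]}$. Its value at $\zeta=1$ is $\sigma_0$. Define
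$$\Lambda^0\sigma_0=\sum_{k\ge0}\sigma_0^{[k]},\qquad\Lambda^1\sigma_0=\sum_{k\ge1}\sigma_0^{[k]}.$$

**Lemma 3.2.** *Let $\sigma_P\ge0$ be a balanced, possibly empty, profile placed after $\sigma_0$. For every $\beta$,*
$$\begin{aligned}\langle\beta,(\Lambda^0\sigma_0,\sigma_P)\rangle&=\langle\beta,(\sigma_0,\sigma_P)\rangle\,1\{\beta\text{ has no link between }M\text{ and }P\},\\\langle\beta,(\Lambda^1\sigma_0,\sigma_P)\rangle&=\langle\beta,(\sigma_0,\sigma_P)\rangle\,1\{\beta\text{ has a link between }L\text{ and }R\}.\end{aligned}\tag{3.3}$$
*Moreover, $\Lambda^0\sigma_0$ and $\Lambda^1\sigma_0$ involve only profiles $\sigma\le0$.*

*Proof.* Put $w(\beta)=\sum_k\zeta^k\langle\beta,(\sigma_0^{[k]},\sigma_P)\rangle$. This is a product over links of determinants of the rotated vectors. Up to the signs $(-1)^a$, these vectors are as follows.

| | $L$ | $M$ | $R$ | $P$ |
|---|---|---|---|---|
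| up-step | $(1,\alpha)$ | $(1,\alpha)$ | $(1,0)$ | $(1,0)$ |
| down-step | $(0,1)$ | $(\alpha',1)/\zeta$ | $(\alpha',1)$ | $(0,1)$ |

Assume that $w(\beta)$ is not identically zero. A link inside one part must then join opposite steps, and it has weight $1$.

No link joins cyclically adjacent parts. Suppose, for example, that $a\in L$ is linked to $b\in M$. The steps between them are paired among themselves, and two up-steps there cannot be linked. So these steps have sum at most $0$. But the height after $a$ is at most $0$, and the height before $b$ is at least $0$. Hence both heights vanish. Then $a$ and $b$ are both up-steps, and their link has weight $0$. The other three adjacent pairs are treated in the same way.

By planarity, links between $M$ and $P$ exclude links between $L$ and $R$.

Suppose there are links between $M$ and $P$. A link between opposite steps has weight $1$ or $\zeta^{-1}$. Up–up and down–down links are equal in number, and one of each contributes $\pm(\zeta^{-1}-1)$. The link nearest to $R$ joins a down-step of $M$ to an up-step of $P$, because the steps it encloses in each of these two parts are balanced. That link has weight $\zeta^{-1}$. Thus $w(\beta)\in\zeta^{-1}\mathbb C[\zeta^{-1}]$.

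In the same way, links between $L$ and $R$ give $w(\beta)\in\zeta\mathbb C[\zeta]$. With neither kind of link, $w(\beta)$ is constant. Since $w(\beta)=\langle\beta,(\sigma_0,\sigma_P)\rangle$ at $\zeta=1$, (3.3) follows.

For the last claim, suppose that the greatest height reached by a profile in $\Lambda^i\sigma_0$ is $m\ge1$. Choose a profile $\sigma^*$ in $\Lambda^i\sigma_0$ that reaches $m$ and is maximal for the pointwise order. Let $\sigma_P$ consist of $m$ up-steps followed by $m$ down-steps. Read $(\sigma^*,\sigma_P)$ cyclically from the top of $\sigma_P$. Let $\beta$ link each down-step to the first later step that returns to its starting height.

Any other $\sigma$ with $\langle\beta,(\sigma,\sigma_P)\rangle=1$ is obtained by reversing some links, so it lies above $\sigma^*$. The left side of (3.3) therefore equals the coefficient of $\sigma^*$, which is nonzero. However, $\beta$ links the first down-step of $P$ to a step outside $P$. If $\langle\beta,(\sigma_0,\sigma_P)\rangle=1$, that step lies in $M$. So the right side of (3.3) is zero, a contradiction. ∎

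For the opposite sign pattern $\sigma_L,\sigma_R\ge0\ge\sigma_M$, define $\Lambda^1\sigma_0$ by reversing all steps, applying $\Lambda^1$, and reversing back. It then involves only profiles $\sigma\ge0$.

## 4 Fredholm determinants

### 4.1 Definition

Let $h$ be piecewise constant, with jumps $J_a$ at $z_a$ and value $h_\infty$ near infinity. Jumps need not be at marked points. We assume:

**(C)** Near each corner of each face $f$, we have $h\ge t_f$ on the adjacent peak and $h\le t_f$ on the adjacent valley.

Using principal branches, set
$$\ell_f(z)=-\sum_aJ_a\log(z-z_a)\mp i\pi(t_f-h_\infty),\qquad\pm\operatorname{Im}z>0.\tag{4.1}$$
On $\mathbb R\pm i0$ its imaginary part is $\pm\pi(h-t_f)$. So $\ell_f$ is analytic across every interval on which $h=t_f$.

For each face choose $p_f\in\mathbb H$, and join it to the four corners of $f$ by bounded smooth arcs in $\mathbb H$. All these arcs must be disjoint except at their endpoints, and must meet each other and $\mathbb R$ at nonzero angles. An arc together with its mirror image forms a *leg*, oriented from $\bar p_f$ to $p_f$. Let $m_f$ be the affine function that agrees with $\ell_f$ at $p_f$ and $\bar p_f$.

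Put $\zeta_f=\xi_f^{-1}$ if $f$ is low and $\zeta_f=\xi_f$ if $f$ is high. Put $\alpha_f=(1-\zeta_f)\eta_f$ and $\alpha'_f=\eta_f^{-1}$.

The legs of $f$ cut the plane into four sectors, containing $P_f,L_f,M_f,R_f$. On these sectors let $g_f(z)$ equal $I,g_L,g_M,g_R$ respectively, with the parameters of $f$ in (3.2). If $f$ is high, conjugate these matrices by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Define
$$g[\ell]=\begin{pmatrix}g_{11}&g_{12}e^{-\ell}\\g_{21}e^{\ell}&g_{22}\end{pmatrix},\qquad Y_0(z)=\prod_fg_f(z)[m_f(z)],$$
where $f$ stands to the left of $f'$ whenever $V_{f'}\subset V_f$. Subscripts $+$ and $-$ denote boundary values from the left and the right of a contour.

On the four legs of $f$, from left to right, let
$$c=-\alpha_f,\quad-\alpha_f'/\zeta_f,\quad\alpha_f/\zeta_f,\quad\alpha'_f.$$
On the leg of $f$ through $x_j$, define
$$(u,w)=\begin{cases}\big(Y_{0-}e_2,\ c\,(e^{\ell_f}-e^{m_f})\big),&j\text{ odd},\\\big(Y_{0-}e_1,\ -c\,(e^{-\ell_f}-e^{-m_f})\big),&j\text{ even}.\end{cases}\tag{4.2}$$
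Our kernel on the union of all legs is
$$\mathcal K_{Q,\mathbf t}(z,z')=\frac1{2\pi i}\,\frac{u(z)\wedge u(z')}{z-z'}\,w(z').\tag{4.3}$$
We write
$$\tau_Q[h]=\det(1+\mathcal K)=\sum_{n\ge0}\frac1{n!}\int\det[\mathcal K(z_i,z_j)]_{i,j\le n}\,dz_1\cdots dz_n,$$
and $\Phi_Q[h]$ for the integral (1.3).

The matrix $g_{f-}^{-1}g_{f+}$ is lower triangular on legs through odd corners and upper triangular on legs through even corners. Put $J=(g_{f-}^{-1}g_{f+})[\ell_f]$ and $J_0=(g_{f-}^{-1}g_{f+})[m_f]$. Direct multiplication gives
$$Y_{0+}=Y_{0-}J_0,\qquad Y_{0-}JJ_0^{-1}Y_{0-}^{-1}v=v+w\,(v\wedge u)\,u.\tag{4.4}$$

**Lemma 4.1.** *The kernel is bounded, and $\tau_Q$ is holomorphic in $\mathbf t$ and in $(\alpha_f,\alpha_f')$ on $\{\zeta_f\ne0\}$. Let $h_n\to h$ weakly, with $h_n$ uniformly bounded and equal to $h_\infty$ outside a fixed interval. Suppose that (C) holds on neighbourhoods of a fixed size. Then $\tau_Q[h_n]\to\tau_Q[h]$ locally uniformly in the parameters. The same holds if the legs move with $n$, with (C) holding around the points where they cross $\mathbb R$.*

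*Proof.* Near an odd corner $x$, up to a bounded term,
$$\operatorname{Re}\ell_f(z)=\int_{x-r}^{x+r}(h(s)-t_f)\frac{s-\operatorname{Re}z}{|s-z|^2}\,ds.$$
By (C), the integrand is nonpositive except between $x$ and $\operatorname{Re}z$. That part is bounded because the leg is non-tangential. Even corners are symmetric. So $w$ is bounded.

On each leg, $u$ is the restriction of an entire function. For legs through the same corner, these entire functions are proportional, by triangularity. Hence the quotient in (4.3) is bounded for two points on one leg, or on two legs through one corner. Two other legs can meet only at $p_f$ or $\bar p_f$. There $w$ vanishes, and $|w(z')|\le C|z-z'|$.

These bounds are uniform in $n$, and the kernels converge pointwise. Hadamard's inequality and dominated convergence finish the proof. ∎

### 4.2 Removing a face

Let $f$ be innermost. We say that $h$ is *integer on $f$* if $h=t_f+\sigma_0$ on $V_f$. Here $\sigma_0=(\sigma_L,\sigma_M,\sigma_R)$ has its steps at distinct interior points of $L_f,M_f,R_f$. Its three parts are balanced, nonnegative on the peaks and nonpositive on the valleys.

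Let $h^\sigma$ be obtained from $h$ by replacing $\sigma_0$ with $\sigma$. Let $Q'$ be $Q$ with $f$ removed, so that $V_f$ becomes a single arc. If $Q'$ is empty, set $\Phi_{Q'}=1$.

**Proposition 4.2.** *Let $h$ be integer on $f$. Write $\sum c_\sigma\sigma$ for $\Lambda^0\sigma_0$ if $f$ is low, and for $\Lambda^1\sigma_0$ if $f$ is high. Then*
$$\sum_\sigma c_\sigma\frac{U(h^\sigma)}{U(h)}\Phi_{Q'}[h^\sigma]=\begin{cases}\Phi_Q[h],&f\text{ low},\\\Phi_{Q'}[h]-\Phi_Q[h],&f\text{ high},\end{cases}\tag{4.5}$$
*provided that the levels satisfy $t_k\le t_{k'}$ whenever $k\prec k'$.*

*Proof.* **Step 1: terraces.** Replace the jump at each corner by a short monotone staircase that takes the value $t_k$ for every face $k$ at that corner. This can be done without changing $h$ on $V_f$. Move the legs of $k$ to cross $\mathbb R$ inside the corresponding steps, so that legs of different faces become disjoint. By Lemma 4.1, it suffices to treat such data.

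Now $\ell_k$ is analytic in a thin neighbourhood $\mathcal O_k$ of the legs of $k$. These neighbourhoods are disjoint, and each has four boundary components.

**Step 2: replacing legs by loops.** In $\mathcal O_k$ draw three disjoint counterclockwise loops: one around $M_k$, one around $R_k$, and one around $L_k\cup M_k$ enclosing the first. Let $\hat g_k$ equal $I$ outside the loops. Let it equal the matrices of the sectors $M_k$ and $R_k$ inside the first two loops, and that of $L_k$ in the remaining region. Then $\hat g_k=g_k$ near $\partial\mathcal O_k$.

Each jump $\hat g_{k-}^{-1}\hat g_{k+}$ is unipotent and triangular; call its off-diagonal entry $c$. Define $\hat{\mathcal K}$ by (4.3), with $(u,w)=(e_2,ce^{\ell_k})$ on lower triangular loops and $(u,w)=(e_1,-ce^{-\ell_k})$ on upper triangular loops. Expanding the block determinant gives
$$\det(1+\hat{\mathcal K})=\sum_n\frac1{n!^2}\int\det\Big[\frac1{z_i-z_j'}\Big]^2\prod_i\frac{c\,e^{\ell(z_i)}dz_i}{2\pi i}\prod_j\frac{c\,e^{-\ell(z'_j)}dz'_j}{2\pi i}.\tag{4.6}$$
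Here the $z_i$ run over the lower triangular loops, the $z'_j$ run over the upper triangular ones, and $\ell=\ell_k$ on the loops of $k$.

We claim that (4.6) equals $\tau_Q[h]$. By analyticity we may take all $\alpha_k,\alpha_k'$ small. In both kernels replace $\ell_k$ by $\ell_k^s=m_k+s(\ell_k-m_k)$, for $s\in[0,1]$. At $s=0$ both determinants equal $1$. For the legs this is because $w=0$. For the loops, the integrand in (4.6) is analytic inside an innermost loop carrying a variable.

We use the standard identities for integrable kernels [IIKS, De]. For either kernel, put $\mathbf u=(1+\mathcal K)^{-1}u$ and
$$X(z)v=v+\frac1{2\pi i}\int\frac{v\wedge u(z')}{z'-z}\,w(z')\,\mathbf u(z')\,dz'.$$
Then $X_\pm u=\mathbf u$ and $X_+v=X_-\big(v+w(v\wedge u)u\big)$. Moreover
$$\partial_s\log\det(1+\mathcal K)=\frac1{2\pi i}\int(\mathbf u'\wedge\mathbf u)\,\partial_sw\,dz.\tag{4.7}$$

Set $Y=XY_0$ for the legs and $\hat Y=X$ for the loops. By (4.4), $Y$ has the jumps $(g_{k-}^{-1}g_{k+})[\ell_k^s]$, and $\hat Y$ has the corresponding jumps with $\hat g_k$. So $Y\,g_k[\ell_k^s]^{-1}$ and $\hat Y\,\hat g_k[\ell_k^s]^{-1}$ are analytic in $\mathcal O_k$. The points $p_k,\bar p_k$ are removable, because the Cauchy integral of a bounded density is locally square integrable. Both $Y$ and $\hat Y$ have determinant $1$ and tend to $I$ at infinity. By Liouville's theorem, $Y=\hat Y$ outside the sets $\mathcal O_k$ and near their boundaries.

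Let $a=(Y^{-1}Y')_{11}$. Across a triangular jump one computes $a_+-a_-=c\,e^{\pm\ell_k^s}\,\mathbf u'\wedge\mathbf u$, with the plus sign in the lower triangular case. So the integrand in (4.7) is $(\ell_k-m_k)(a_+-a_-)$. By Cauchy's theorem, (4.7) equals
$$-\frac1{2\pi i}\sum_k\oint_{\partial\mathcal O_k}(\ell_k-m_k)\,a\,dz.$$
The same computation applies to $\hat Y$ and gives the same value. This proves the claim. It also shows that $\tau_Q$ does not depend on the choice of legs.

**Step 3: residues.** In (4.6), integrate over the loops of $f$, starting with the inner ones. The poles of $e^{\ell_f}$ in $V_f$ are the up-steps, and those of $e^{-\ell_f}$ are the down-steps. The residue at step $a$ is $(-1)^aU(h^{\sigma^a})/U(h^\sigma)$, where $\sigma$ is the current profile. The sign arises because $e^{\ell_f}$ has sign $(-1)^{h-t_f}$ on $V_f$.

By Cauchy's determinant formula, taking this residue changes the integrand in every remaining variable exactly as reversing step $a$ does. Comparing with (3.1), a loop with entry $c$ acts on the steps inside it by $\exp(c\mathsf F)$ or $\exp(c\mathsf E)$. Together, the three loops apply the three sector matrices of $f$ to the three parts of $\sigma_0$.

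Averaging over $\eta_f$ keeps the balanced profiles $\sigma$. For each of them, the remaining series is (4.6) for $Q'$ and $h^\sigma$. The $\xi_f$-integral sums the coefficients of $\xi_f^k$ over $k\le0$. For a low face this gives $\Lambda^0\sigma_0$. For a high face it gives $\sigma_0-\Lambda^1\sigma_0$. ∎

## 5 Convergence of the merge tree

### 5.1 The reflection principle

Let $V$ be an open arc. Consider data $h^\sigma$ that equal $t+\sigma$ on $V$ and agree elsewhere, where the balanced profiles $\sigma$ have their steps at fixed points of a compact arc $V_0\subset V$. Let $K$ be an optional set, and let $O$ be the component of $\Omega^\delta\setminus K$ that borders $V$.

**Lemma 5.1.** *Let $A$ be an event with the following properties.*

- *On $A$, we have $K\cap V=\emptyset$, and the boundary values of $O$ outside $V$ all equal $t$.*
- *$A$ is determined by $K$ and the field outside $O$.*
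- *For each $\sigma$, $\lim_{\epsilon\to0}\limsup_{\delta\to0}\mathbb P_{h^\sigma}[A,\ \operatorname{dist}(K,V_0)<\epsilon]=0$.*

*If $\sum c_\sigma U_\sigma\equiv0$, then $\sum c_\sigma U(h^\sigma)\,\mathbb P_{h^\sigma}[A]\to0$ as $\delta\to0$.*

*Proof.* Fix a profile $\sigma_0$ and put $A_\epsilon=A\cap\{\operatorname{dist}(K,V_0)\ge\epsilon\}$. Given $K$, the field outside $O$ has the same law for every $\sigma$. So (2.2) gives
$$\sum_\sigma c_\sigma\frac{Z(h^\sigma)}{Z(h^{\sigma_0})}\mathbb P_{h^\sigma}[A_\epsilon]=\mathbb E_{h^{\sigma_0}}\Big[1_{A_\epsilon}\sum_\sigma c_\sigma\frac{Z_O(\sigma)}{Z_O(\sigma_0)}\Big],$$
where $Z_O$ is the partition function of $O$. The relation $\sum c_\sigma U_\sigma=0$ holds for all positions of the steps. By Lemma 2.4(2), the inner sum therefore tends to $0$ uniformly in $O$. Apply Lemma 2.4(1) on the left, and let $\epsilon\to0$. ∎

### 5.2 Proof of Theorem 1.1

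If a valley side of a face $f$ has value above $b_f$, both sides of (1.2) vanish. We exclude this case.

For the induction we allow piecewise constant data with further jumps. We assume $b_f\le a_g$ for $f\prec g$, and impose the following conditions on each arc that is a side of a face $f$:

- on a peak, $h\ge b_f$; on $I_{2N}$, $h$ is a constant greater than $b_f$;
- on a valley, either $h\le a_f$, or $h$ is a constant at most $b_f$.

We set $\Phi_Q(\mathbf t)=0$ if $h>t_f$ on a valley that is a side of $f$. At all other vertices of the box, (C) holds, because the faces at a corner form a chain. The same chains show that a peak adjacent to a corner of $f$ lies entirely above $a_f$.

By Lemma 2.1, it suffices to prove that $\mathbb P_h[E]\to\Delta\Phi_Q[h]$ for such data. We use induction on the number of faces; with no face, both sides equal $1$.

Let $f$ be innermost, and drop the index from $L,M,R,V,P$. Let $E'$ be the event (2.1) for $Q'$, and let $\Delta'$ be the difference operator for $Q'$. If $f$ is not the root face, let $f_0$ be its neighbour. The event $E'$ contains the following information.

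- If $f$ is low, the two peaks adjacent to $V$ are joined at level $a_{f_0}\ge b_f$. We say that $V$ is *enclosed*. For the root face, $P$ itself encloses $V$.
- If $f$ is high, $V\not\leftrightarrow_{b_{f_0}}P$, where $b_{f_0}\le a_f$.

Define $F_t=\{M\not\leftrightarrow_tP\}$ if $f$ is low, and $F_t=\{L\leftrightarrow_tR\}$ if $f$ is high. By the two facts above and planarity,
$$1_E=1_{E'}(1_{F_{b_f}}-1_{F_{a_f}})\quad(f\text{ low}),\qquad1_E=1_{E'}(1_{F_{a_f}}-1_{F_{b_f}})\quad(f\text{ high}).$$
So it suffices to show, for $t=t_f\in\{a_f,b_f\}$, that
$$\mathbb P_h[E'\cap F_t]\longrightarrow\begin{cases}\Delta'\Phi_Q[h],&f\text{ low},\\\Delta'\big(\Phi_{Q'}[h]-\Phi_Q[h]\big),&f\text{ high}.\end{cases}\tag{5.1}$$

Suppose first that a valley among $L,M,R$ lies above $t$. Then $\Phi_Q=0$. For low $f$, the event $F_t$ is empty. For high $f$, it is certain and $h\ge b_{f_0}$ on $V$, so (5.1) is the induction hypothesis. From now on $h\ge t$ on the peaks in $V$, and $h\le t$ on the valleys in $V$.

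**Step 1: the dependence of $E'$ on $V$.**

Let $f$ be low. On $E'\cap F_t$, the set $K=K_t(P)$ avoids $V$ and contains a path enclosing it. Let $O$ be the component of $\Omega^\delta\setminus K$ bordering $V$. The rest of the boundary of $O$ lies in the cluster of the enclosing path.

At levels $s\ge t$, paths from $P$ do not enter $O$. At levels $s<t$, a path that enters $O$ can be rerouted along that cluster. If it ends in $V$, it can instead be made to end on either peak adjacent to $V$. For every event $\mathrm{Iso}(e,\cdot)$ occurring in $E'$, one of these two peaks lies on the same side of $e$ as $V$. Thus $E'\cap F_t$ is determined by $K$ and the field outside $O$. It is also a $V$-event, since wiring $V$ changes nothing.

Let $f$ be high, and let $E'_V$ be the event $E'$ computed with $V$ wired. Then $E'\cap F_t=E'_V\cap F_t$. Indeed, at levels $s\ge b_{f_0}$ the arc $V$ is not joined to $P$. At lower levels $L$ and $R$ lie in $\{\phi>s\}$, and they are joined by a path that separates $M$ from $P$. For data with $h\ge t$ on all of $V$, we have $E'=E'_V$ for the same reason.

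**Step 2: reduction to integer data.**

First set $h=t$ on a short piece of $V$ at each of its two ends. On a small arc $V^*$ around such an end, the old and the new data are both monotone. Wiring $V^*$ therefore has no effect, and $E'\cap F_t$ is a $V^*$-event. By Lemma 2.3, its probability changes by an amount that vanishes with the length of the piece.

Next, cut the rest of $L$, $M$ and $R$ into short intervals. On each interval replace $h-t$ by a balanced profile with the same sign and the same integral, of uniformly bounded height. These data converge weakly to $h$ as the intervals shrink.

For low $f$, Lemma 2.3 applies by Step 1. For high $f$, the event $E'_V\cap F_t$ is both an $(L\cup M)$-event and an $(M\cup R)$-event, because $h\le t$ on $M$. We apply Lemma 2.3 twice, once on each side of an interior point of $M$.

By Lemma 4.1, the right side of (5.1) is continuous under all these approximations. So we may assume that $h$ is integer on $f$. We now prove, with $c_\sigma$ as in Proposition 4.2, that
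$$U(h)\,\mathbb P_h[E'\cap F_t]=\sum_\sigma c_\sigma U(h^\sigma)\,\mathbb P_{h^\sigma}[E']+o(1).\tag{5.2}$$

**Step 3: low faces.**

Lemma 3.2 with empty $\sigma_P$, together with Lemma 3.1, gives $U_{\sigma_0}=\sum c_\sigma U_\sigma$. Apply Lemma 5.1 with $K=K_t(P)$ and $A=E'\cap\{K\cap V=\emptyset\}$. Its hypotheses hold by Step 1 and Lemma 2.2(3). Under $h$, the event $A$ is $E'\cap F_t$. Every $\sigma$ with $c_\sigma\ne0$ is nonpositive, so under $h^\sigma$ it is almost surely $E'$. This proves (5.2).

**Step 4: high faces.**

Write $1_{E'_V}$ as a linear combination of indicators of basic $V$-events $A$. We may assume that each of them includes $V\not\leftrightarrow_tP$, since $E'_V$ does. It suffices to prove (5.2) with $A$ in place of $E'$.

Let $K^+\supset K_t(P)$ be the union of clusters that determines $A$. Let $K^-$ be the closure of the set of points joined to $K^+\cup P$ by a path in $\{\phi<t\}$. Put $A_1=A\cap\{K^-\cap V=\emptyset\}$. On $A_1$, the component of the complement of $K^+\cup K^-$ bordering $V$ has boundary values $t$ outside $V$. Lemma 2.2(3), applied first to $K^+$ and then to $K^-$ in the complement of $K^+$, gives the last hypothesis of Lemma 5.1.

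On $A$, a path from $L$ to $R$ at level $t$ avoids $K^+$ and shields $M$ from $K^-$. Hence
$$\mathbb P_h[A\cap F_t]=\mathbb P_h[A_1]-\mathbb P_h\big[A_1,\ K_t(R)\cap(L\cup M)=\emptyset\big].\tag{5.3}$$

Let $\sum c'_{\sigma'}\sigma'=\Lambda^0(\emptyset,\sigma_L,\sigma_M)$. All $\sigma'$ that occur are nonpositive, and $U_{(\sigma_L,\sigma_M)}=\sum c'_{\sigma'}U_{\sigma'}$. Apply Lemma 5.1 on the arc $L\cup M$, with the optional set $K^+\cup K^-\cup K_t(R)$. It shows that $U(h)$ times the last probability in (5.3) equals
$$\sum_{\sigma'}c'_{\sigma'}\,U(h^{(\sigma',\sigma_R)})\,\mathbb P_{h^{(\sigma',\sigma_R)}}[A_1]+o(1).$$

By (3.3), with $\sigma_R$ in the role of $\sigma_P$, the combination $\sum c'_{\sigma'}(\sigma',\sigma_R)$ pairs with $\beta$ to give $\langle\beta,\sigma_0\rangle$ if $\beta$ has no link between $L$ and $R$, and $0$ otherwise. The combination $\Lambda^1\sigma_0$ accounts for the remaining $\beta$. By Lemma 3.1,
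$$U_{\sigma_0}-\sum c'_{\sigma'}U_{(\sigma',\sigma_R)}=\sum c_\sigma U_\sigma.$$
A second use of Lemma 5.1, now on $V$ with the event $A_1$, gives
$$U(h)\,\mathbb P_h[A\cap F_t]=\sum c_\sigma U(h^\sigma)\,\mathbb P_{h^\sigma}[A_1]+o(1).$$
Every $\sigma$ in this sum is nonnegative, so $A_1=A$ almost surely under $h^\sigma$. This proves (5.2).

**Step 5: conclusion.**

For low $f$, each $h^\sigma$ in (5.2) is at most $t\le a_{f_0}$ on the new valley $V$. For high $f$, it is at least $t\ge b_{f_0}$ on the new peak $V$. So the induction hypothesis applies, and $\mathbb P_{h^\sigma}[E']\to\Delta'\Phi_{Q'}[h^\sigma]$. Proposition 4.2 now turns (5.2) into (5.1). ∎

To obtain (1.4), apply (5.2) to the high face $\{2,3,4,5\}$ with $\sigma_0=(+,-,+,-)$. Here $\Lambda^1\sigma_0=(+,+,-,-)$, so the valley $I_3$ is raised to $t+2$. By (2.4), the remaining event amounts to reflecting $h_6$ to $2s-h_6$. The resulting ratio of the functions $U$ is (1.4).

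### 5.3 Proof of Theorem 1.2

We must show that two merges do not occur at the same height in the limit. Assume that the valley values are distinct. Divide the range of levels into *special cells* $(h_j-\eta,h_j+\eta]$ and $O(1/\epsilon)$ *ordinary cells* of length at most $\epsilon$. Call a configuration *bad* if some cell contains two merges, or if a peak takes part in a merge in its own special cell.

**Lemma 5.2.** *If $\Omega$ is a square, then*
$$\lim_{\eta\to0}\limsup_{\epsilon\to0}\limsup_{\delta\to0}\mathbb P[\mathrm{bad}]=0.$$

*Proof.* **Special cells.** Fix a level $v$. If a valley has value $v$, wire it to its two neighbouring peaks. Lowering the level from $v+\eta$ to $v-\eta$ is the same as raising all the data by $2\eta$. Do this in $N$ stages, each on the arc around one peak that runs between the midpoints of its two valleys.

At each stage, the wired partition of the peaks is determined by $V$-events, for a slightly larger arc $V$. By Lemma 2.3, its laws at the two levels are close for small $\eta$. The two partitions are ordered, so they coincide with high probability. The only possible merge in the cell is then the one between the neighbours of that valley.

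**Ordinary cells.** Consider a cell $(t-\epsilon,t]$. Throughout it, the boundary arcs above the level are the same, and we call them positive. Constants below may depend on $\eta$.

Let $B$ be a union of positive arcs, and let $K$ be the first passage set at level $t$ of the other positive arcs. Put $\mathcal A=\{K\cap B=\emptyset\}$, and let $Y$ be the mass of excursions from $B$ that hit $K$. Raise the data to $t-\epsilon$ wherever they are lower. Then (2.4) gives, on $\mathcal A$,
$$\mathbb P[K\leftrightarrow_{t-\epsilon}B\mid K]\le C\epsilon Y.\tag{5.4}$$

We claim that $\mathbb E[Y^2;\mathcal A]\le C$ after discarding an event of probability $O(\delta)$. Let $d(z)$ be the distance from $z$ to the endpoints of $B$, and let $d_K$ be its minimum over $K$. Apply Lemma 2.2 with $W=B$ and $r$ small.

In part (2) take $\kappa=1$, and let $W'$ be the boundary within $2\rho$ of the endpoints. On $\{d_K<\rho\}$ we have $D_K(1_{W'})\ge c$. Also $\nu(W',\partial G\setminus W_{2r})\le C\rho$ in the square. So $\mathbb P[\mathcal A,\ d_K<\rho]\le C\rho$ for $\rho\ge C\delta$. We discard $\{d_K<C\delta\}$.

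Let $\mathcal N=\{z:\operatorname{dist}(z,B)\le c\,d(z)\}$. For small $c$, the harmonic extension of $(h-t)\sin\theta$ is at least $\eta/2$ on $\mathcal N$. By Dirichlet's principle, the excursions from $B$ that hit $K\cap\mathcal N$ have mass at most $4\eta^{-2}D_K((h-t)\sin\theta)$. Those that hit $K\setminus\mathcal N$ have mass at most $C+C\log(1/d_K)$, as one sees from the test function
$$\min\Big\{1,\ \frac{\operatorname{dist}(z,B)}{c\max(d_K,d(z))}\Big\}.$$
Together with Lemma 2.2(1), this proves the claim.

Next, let $K_1$ and $K_2$ be two distinct clusters of $K$, attached to prescribed sets of positive arcs. Let $C_{12}$ be the mass of excursions between them in the complement of $K$. We claim that $C_{12}$ is tight on $\mathcal A$, uniformly in $t$, as $\delta\to0$.

To see this, first explore $K'=K\setminus K_1$. By Lemma 2.2(3), with high probability $K'$ stays at distance more than $3r$ from the arcs of $K_1$, for small $r$. In the complement of $K'$, take $W=\partial K'$. Then
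$$C_{12}\le D_{K_1}(1_{W_r})+\nu(W,\partial G\setminus W_r).$$
The first term is tight by Lemma 2.2(2), and the second is bounded.

Now condition on all clusters of positive arcs at level $t$. Call a pair of clusters *close* if the mass of excursions between them exceeds $x$. By (2.4), with probability at least $1-C\epsilon^2x$, no merge in the cell joins different components of the graph of close pairs.

On that event, suppose that two merges occur. Then a close pair exists, and at least three clusters take part in merges. One of these three, attached to a union of arcs $B$, does not belong to the close pair. Ignoring the cluster of $B$ only increases the excursion mass between the pair. So (5.4) and the Cauchy–Schwarz inequality give
$$\limsup_{\delta\to0}\mathbb P[\text{two merges in the cell}]\le C\epsilon^2x+C\epsilon\,\omega(x),$$
where $\omega(x)\to0$ as $x\to\infty$. Sum over the cells, let $\epsilon\to0$, and then let $x\to\infty$. ∎

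*Proof of Theorem 1.2.* A configuration that is not bad has a merge tree whose heights lie in an admissible box made of cells. These box events are disjoint. By Theorem 1.1 and Lemma 5.2, the sum of their limiting probabilities tends to $1$ as the cells shrink.

The limits in (1.2) depend only on the points $x_j$, and every marked Jordan domain is conformally equivalent to a marked square. So the same conclusion holds in every $\Omega$. Each box event determines $(H^\delta_{ij})$ up to the size of the cells. This proves convergence in law and conformal invariance.

The argument for special cells, applied to any fixed level other than a valley value, shows that the limit has no merge at that level. Hence (1.2) gives the probabilities of the limit law for admissible boxes whose endpoints avoid the valley values. The remaining boxes follow by right-continuity. The statement about the density follows from Lemma 4.1.

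Finally, couple fields with different boundary values through the same zero-boundary GFF. By the maximum principle, $|H_{ij}^\delta(h)-H^\delta_{ij}(h')|\le\|h-h'\|_\infty$. This gives the Lipschitz bound, and it extends the convergence to the case of equal valley values. ∎
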